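# Localization at the lowest Landau level for short range impurities of arbitrary density

Claude

*Autonomous unpublished manuscript*

## Abstract

Electrons in the lowest Landau level with Poisson distributed, repulsive short range impurities are studied by means of coherent states at the impurity positions. The impurities may be identical and need not be dilute. We prove that dynamical localization holds in a neighborhood of the Landau level if and only if the number $\rho$ of impurities per flux quantum differs from one. The Hall conductance there is $e^2/h$ for $\rho<1$ and zero for $\rho>1$. For $\rho<1$ the mean square range of the zero modes is obtained exactly. For dilute impurities with a bounded density of strengths, localization is proved at all energies.

## 1. Introduction

The plateaus of the integer quantum Hall effect [1] require that impurities localize most states of a Landau level and leave the Hall current unchanged. Point impurities are the simplest model of this mechanism [2].

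Ishikawa, Maeda and Tadaki [3] studied them in the von Neumann lattice representation. They argued from perturbation theory that the states split off from a Landau level $E_l$ are localized. Their argument assumes that all impurities are far apart, and it excludes a window $|E-E_l|<\delta$.

Dorlas, Macris and Pulé [4] later proved localization without a window. They require impurities on a lattice, random strengths and a sufficiently strong field. Less is known for random positions. Brézin, Gross and Itzykson [5], extending Wegner [6], computed the density of states. Its low energy part has been attributed to rare clusters and holes [7]. The degeneracy of the level and the completeness of random coherent states were studied in [8]. On a torus, the zero modes have Chern number one [9]. Localization for Poisson potentials has been proved at the bottom of the spectrum without a field [10], and general Landau Hamiltonians are known to delocalize at energies whose location is not determined exactly [11]. To our knowledge, localization at the Landau level has not been proved for Poisson point impurities at any density.

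We settle this question for every density, within the lowest Landau level. For $\rho\ne1$, localization holds on an interval $[0,E_0]$ that includes the level itself (Theorem 5). For $\rho=1$ it fails on every such interval (Theorem 8). Thus the density of the von Neumann lattice is the exact critical point of a quantum Hall transition (Theorem 7).

Two difficulties have to be overcome. A Poisson configuration has arbitrarily large clusters and holes, so there is no gap and the density theorems for separated sets [12] do not apply. Identical impurities also offer no coupling constant to average over. We use the exact density of states in place of this average, and we compare systems in slightly different magnetic fields.

The representation and the density of states are given in Section 2, and localization is proved in Section 3. The Hall conductance is computed in Section 4. The critical density is treated in Section 5, and Section 6 is a summary.

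## 2. Coherent states on random positions

We take the von Neumann lattice spacing $\sqrt{2\pi\hbar/eB}$ as the unit of length, measure energy from the lowest Landau level, and write $z=X_1+iX_2$. In the field $tB$ the level is the space $\mathcal H_t\subset L^2(\mathbb C)$ of functions $f(z)e^{-\pi t|z|^2/2}$ with $f$ entire. Its projection $\Pi_t$ has kernel $t\,k^t_w(z)$, where

$$k^t_w(z)=e^{\pi t(z\bar w-|z|^2/2-|w|^2/2)},\qquad |k^t_w(z)|=e^{-\pi t|z-w|^2/2},\qquad k^s_wk^t_w=k^{s+t}_w. \tag{2.1}$$

Multiplication by $k^s_w$ maps $\mathcal H_t$ into $\mathcal H_{t+s}$. We omit the index $t=1$ and write $|w\rangle=k_w$. For $\psi\in\mathcal H_t$ we have $|\psi(z)|^2\le t\|\psi\|^2$. The mean value inequality also bounds $|\psi(z)|^2$ by a constant times $\int_{|w-z|<1}|\psi|^2$.

The positions $z_j$ form a Poisson process of intensity $\rho$. The strengths $g_j\in[1,g_+]$ are independent and identically distributed, and $g_j\equiv1$ is allowed. Define $A:\mathcal H\to\ell^2$ on its maximal domain by $(A\psi)_j=\sqrt{g_j}\,\psi(z_j)$. The Hamiltonian and the overlap matrix are

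$$H=A^*A=\sum_jg_j|z_j\rangle\langle z_j|,\qquad G=AA^*,\quad G_{jj'}=\sqrt{g_jg_{j'}}\,\langle z_j|z_{j'}\rangle. \tag{2.2}$$

The partial isometry $U$ in $A=UH^{1/2}$ identifies their nonzero spectral parts. Functions of $H$ are extended by zero on $\mathcal H^\perp$, and $P_E=1_{[0,E]}(H)$ is the Fermi projection.

For $x\in\mathbb Z^2$, let $\chi_x$ be the restriction to the unit cell centered at $x$, on $L^2$ or on $\ell^2$. Let $n_x$ be the number of impurities in this cell. The cells with $|y-x|\le L$ form the ball $B_L(x)$, with restriction $\chi_{x,L}$.

The trace per area $\tau(F)=\mathbb E\,\mathrm{tr}\,\chi_0F\chi_0$ is cyclic on operators covariant under magnetic translations. We put $N(E)=\tau(P_E)=\mathbb E\langle0|P_E|0\rangle$. The Hilbert–Schmidt norm is $\|\cdot\|_2$. A function of $x$ is *rapidly decreasing* if it is $O(|x|^{-p})$ for every $p$. A covariant $F$ is *short ranged* if $\mathbb E\|\chi_xF\chi_0\|_2^2$ is rapidly decreasing. The positive constants $C,c,\kappa$ may change from line to line.

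The following formula is due to [5]. Since the rest of the paper depends on it, we include a proof, based on Wegner's counting of Euler circuits [6].

**Theorem 1.** Let $Y=\sum_jg_je^{-\pi|z_j|^2}$ and $Z(\zeta)=\mathbb E(Y-\zeta)^{-1}$. Then

$$N(E)=\pi^{-1}\arg Z(E+i0),\qquad0<E<1. \tag{2.3}$$

It has the following consequences.

1. $N(0)=\max(1-\rho,0)$.
2. If $\rho\neq1$, then $N$ is Hölder continuous on some $[0,E_1]$ with $E_1\le\frac12$. All constants are uniform for $\rho\le1/(2g_+)$.
3. If $\Gamma=\ln(1/E)$ is large and $|\rho-1|\le\Gamma^{-2}$, then $N(E)=\Gamma^{-1}+O(\Gamma^{-2})$.

**Proof**

The moment $m_n=\mathbb E\langle0|H^n|0\rangle$ is a sum over closed walks from the root $0$ through $n$ impurities. Suppose that $r$ distinct impurities are visited $d_1,\dots,d_r$ times. By (2.1), the integral over their positions is the inverse determinant of the Laplacian of the directed graph of the walk, with the root deleted. This determinant is the number $T$ of spanning arborescences. By the BEST theorem the graph has $T\prod_v(d_v-1)!$ Euler circuits [13].

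Give vertex $v$ $d_v$ numbered incoming legs and $d_v$ numbered outgoing legs, and give the root one of each. A walk with one of its $\prod_vd_v!^2$ assignments of legs is the same as a connected pairing of the legs together with an Euler circuit. Hence $T$ cancels, and

$$m_n=\sum_r\frac1{r!}\sum_{d_1+\dots+d_r=n}\#\{\text{connected pairings}\}\prod_v\frac{c_{d_v}}{d_v!},\qquad c_d=\frac{\rho\,\mathbb Eg^d}{d}.$$

The $c_d$ are the cumulants of $Y$. Without the condition of connectedness there are $(n+1)!$ pairings with the root and $n!$ without it. With $\mu_n=\mathbb EY^n$ we therefore have the formal identity $\sum(n+1)\mu_ns^n=\sum m_ns^n\sum\mu_ns^n$, that is,

$$\sum_{n\ge1}\frac{m_n}ns^n=\ln\sum_{n\ge0}\mu_ns^n. \tag{2.4}$$

In particular $m_n\le(n+1)\mu_n\le C(n+1)!$.

Put $\xi(\lambda)=\pi^{-1}\arg Z(\lambda+i0)$. The function $-\ln(-\zeta Z(\zeta))$ has imaginary part in $[0,\pi]$ on the upper half plane, is positive on the negative axis, and vanishes at $-\infty$. It therefore equals $\int_0^\infty(1-\xi(\lambda))(\lambda-\zeta)^{-1}d\lambda$. Expanding at $\zeta\to-\infty$ and using (2.4), we find that $(1-\xi)d\lambda$ has the same moments $m_n/n$ as $(1-N)d\lambda$. The bound on $m_n$ makes this moment problem determinate, so $N=\xi$ almost everywhere.

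The terms of $Y$ form a Poisson process of intensity $\rho\,\mathbb P(g>y)\,dy/y$, which is $\rho\,dy/y$ on $(0,1)$. Mecke's formula then shows that the density $p$ of $Y$ satisfies $yp(y)=\rho\,\mathbb P(Y<y)$ on $(0,1)$. Thus

$$Z(\zeta)=c_\rho\int_0^1\frac{y^{\rho-1}dy}{y-\zeta}+\mathbb E\frac{1_{Y\ge1}}{Y-\zeta},\qquad c_\rho=\rho\,\mathbb P(Y<1)>0. \tag{2.5}$$

So $\xi$ is continuous on $(0,1)$, and (2.3) follows.

For $\rho<1$, (2.5) gives

$$E^{1-\rho}Z(E+i0)=\frac{\pi c_\rho}{\sin\pi\rho}\,e^{i\pi(1-\rho)}+E^{1-\rho}Z_1(E),$$

with $Z_1$ real and analytic for $|E|<1$. This proves 1 and 2 for $\rho<1$. If $\rho\le1/(2g_+)$, the first term has modulus at least $\frac12$, and $Z_1,Z_1'$ are uniformly bounded on $[0,\frac12]$. This gives the uniformity.

For $\rho>1$, the density $p$ is Hölder continuous across $0$. So is $Z(E+i0)$, by the Plemelj–Privalov theorem, and $Z(0)>0$. This proves 1 and 2 for $\rho>1$.

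Under the hypothesis of 3, $y^{\rho-1}=1+O(\Gamma^{-1})$ on $[E,1]$. Then (2.5) has real part $c_\rho\Gamma+O(1)$ and imaginary part $\pi c_\rho(1+O(\Gamma^{-1}))$. This proves 3, and also 1 for $\rho=1$. ∎

The function $N$ is analytic on $(0,1)$. It is not constant there: for $\rho\ge1$ we have $N(0)=0<N(E)$, and for $\rho<1$ a constant $N$ would force $Z_1\equiv0$, contrary to $Z\sim-1/\zeta$. Hence all of $[0,1]$ belongs to the spectrum.

For $\rho\ne1$ we work with an operator that has no zero modes:

$$K=G\ \text{ on }\ell^2\quad(\rho<1),\qquad K=H+1-\Pi\ \text{ on }L^2(\mathbb C)\quad(\rho>1).$$

Let $\nu(I)=\tau(1_I(K))$. On $(0,1)$ it equals $dN$. Also $\nu(\{0\})=0$; for $\rho<1$ this holds because $\tau(UU^*)=1-N(0)=\rho=\tau(1)$. Hence, for some $\alpha\in(0,1]$,

$$\nu(I)\le C|I|^\alpha\quad\text{for intervals }I\subset(-\infty,E_1]. \tag{2.6}$$

If a unit vector $u$ supported in $B_L(x)$ has $\|(K-E)u\|\le\eta$, then $\mathrm{tr}\,\chi_{x,L}1_{[E-2\eta,E+2\eta]}(K)\chi_{x,L}\ge\frac12$. By Markov's inequality,

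$$\mathbb P(\text{such a }u\text{ exists})\le CL^2\,\nu([E-2\eta,E+2\eta]). \tag{2.7}$$

The same bound holds for $E=0$ under the weaker condition $\langle u,Ku\rangle\le\eta$.

## 3. Short range impurities of arbitrary density and dilute impurities

Given $x$ and a large $L$, put $b=\lceil(\ln L)^2\rceil$. Let $K'$ be the operator $K$ built only from the impurities in $B_{2L}(x)$. Call this ball *sparse* if all its cells have $n_y\le b$. This fails with probability at most $e^{-b}$. In a sparse ball,

$$\|\chi_yK'\chi_{y'}\|\le Cb\,e^{-\kappa|y-y'|^2}. \tag{3.1}$$

Our first estimate replaces the missing gap. It uses the room between $\rho$ and $1$ to insert a Gaussian cutoff, a device familiar from interpolation in the Bargmann space [12].

**Theorem 2.** Let $\rho\ne1$ and let $L$ be large. There is an event $\Omega_L(x)$, determined by the impurities in $B_{2L}(x)$, with probability at least $1-e^{-c(\ln L)^2}$. On this event the ball is sparse, and for all $u$ and all real $E\le e^{-2b}$,

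$$\|\chi_{x,2}u\|^2\le e^{-L^{3/4}}\|u\|^2+e^{L}\|u\|\,\|\chi_{x,L}(K'-E)u\|. \tag{3.2}$$

**Proof**

Write $u_y=\|\chi_yu\|$.

*Step 1: a local inequality.* We define an event "$y$ is $n$-good", determined by the impurities in $B_{2n}(y)$, which fails with probability at most $Ce^{-cn}$. It has the following consequence. Let $B_{2L}(x)$ be sparse, let $u$ be supported in $B_L(x)$, and let $y\in B_L(x)$ be $n$-good with $n\le b$. Then

$$u_y^2\le Ce^n\Big[q_y+b\sum_{|y'-y|>n}e^{-\kappa|y-y'|^2}u_{y'}^2\Big], \tag{3.3}$$

where the numbers $q_y\ge0$ do not depend on $n$ and satisfy $\sum_yq_y\le\langle u,K'u\rangle$.

For $\rho<1$, fix $t\in(\rho,1)$ and $s=1-t$. Put $G^t_{jj'}=k^t_{z_{j'}}(z_j)$. Call $y$ $n$-good if the restriction of $G^t$ to $B_n(y)$ is at least $e^{-n}$. After a dilation, $G^t$ is the matrix $G$ for unit strengths and density $\rho/t<1$. So (2.6) and (2.7) give the probability bound.

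Put $v^w_j=\overline{k^s_w(z_j)}\sqrt{g_j}\,u(z_j)$ and $\|v\|_t^2=\langle v,G^tv\rangle$. By (2.1) and the reproducing property of $\Pi_s$,

$$\langle u,K'u\rangle=s\int\|v^w\|_t^2\,d^2w.$$

Let $q_y$ be the contribution of the cell $y$. Since $\|v\|_t\le\sum_j|v_j|$, for $w$ in this cell we have

$$c\,u_y\le\|\chi_{y,n}v^w\|\le e^{n/2}\Big(\|v^w\|_t+\sum_{z_j\notin B_n(y)}|v_j^w|\Big).$$

Squaring and integrating over the cell gives (3.3).

For $\rho>1$, fix $t\in(1,\rho)$ and $s=t-1$. Call $y$ $n$-good if every $f\in\mathcal H_t$ satisfies

$$e^{-n}\|f\|^2\le\sum_{z_j\in B_{2n}(y)}|f(z_j)|^2+\|(1-\chi_{y,n})f\|^2. \tag{3.4}$$

Suppose that a unit vector $f$ violates this, and put $f_1=\chi_{y,n}f$. Then $\|f-f_1\|^2\le e^{-n}$, and

$$t^{-1}\sum_j|\Pi_tf_1(z_j)|^2+\|(1-\Pi_t)f_1\|^2\le Ce^{-n}\Big[1+\sum_{z_j\in B_{2n}(y)}1+\sum_{z_j\notin B_{2n}(y)}e^{n-\kappa|z_j-y|^2}\Big].$$

The bracket has mean $O(n^2)$, so it is below $e^{n/2}$ except with probability $Cn^2e^{-n/2}$. After a dilation, the left side is the form of $K$ for unit strengths and density $\rho/t>1$. Again (2.6) and (2.7) give the probability bound.

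Now apply (3.4) to $f=k^s_y\,\Pi u$ and use $\Pi u=u-(1-\Pi)u$. This gives (3.3) with

$$q_y=c\sum_{z_j\in B_{2L}(x)}e^{-\kappa|z_j-y|^2}|\Pi u(z_j)|^2+c\sum_{y'}e^{-\kappa|y-y'|^2}\|\chi_{y'}(1-\Pi)u\|^2.$$

*Step 2: a weighted lower bound.* Put $\beta=\lceil\frac18\ln L\rceil$ and $M=\lceil\ln L\rceil$. Let $W$ be the set of $y\in B_L(x)$ that are not $\beta$-good. Define $\Omega_L(x)$ by three conditions:

- $B_{2L}(x)$ is sparse;
- every $y\in B_L(x)$ is $b$-good;
- $W$ contains no $M$ points whose mutual distances all lie in $[5b,b^2]$.

By independence, the third condition fails with probability at most $CL^2(Cb^4e^{-c\beta})^M$. Hence $\Omega_L(x)$ has the stated probability.

Let $h(y)=\max(\beta,\,b-\mathrm{dist}(y,W))$, a 1-Lipschitz function. Use (3.3) with $n=b$ on $W$ and $n=\beta$ elsewhere, multiply by $e^{-h(y)}$, and sum over $y$. We have $n\le h(y)$, and $e^{n-h(y)}\le e^{2|y-y'|-h(y')}$ when $|y-y'|>n$. The error terms therefore total at most $Cb\,e^{-\kappa\beta^2/2}\sum_ye^{-h(y)}u_y^2$ and can be absorbed. Thus

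$$\sum_ye^{-h(y)}u_y^2\le C\langle u,K'u\rangle\qquad\text{for }u\text{ supported in }B_L(x). \tag{3.5}$$

*Step 3: an Agmon weight.* Let $W^+$ be the $2b$-neighborhood of $W$. A lattice path that moves a distance $b^2$ must leave $W^+$. Otherwise, consider the points where its distance from the start first reaches $0,10b,\dots,10b(M-1)$. Points of $W$ near them would violate the third condition.

Give a lattice edge length $0$ if both ends lie in $W^+$, and length $e^{-\beta}$ otherwise. Let $\varphi(y)$ be the resulting distance from $y$ to the complement of $B_L(x)$, truncated at $L^{3/4}$. Since $e^{-\beta}L/b^2\gg L^{3/4}$, we have $\varphi=L^{3/4}$ on $B_2(x)$. Moreover $|\varphi(y)-\varphi(y')|\le2e^{-\beta}|y-y'|$. This difference vanishes if $\mathrm{dist}(y,W)\le b$ and $|y-y'|\le b$.

The function $F=e^\varphi-1$ is supported in $B_L(x)$. For any $u$,

$$\langle Fu,(K'-E)Fu\rangle=\mathrm{Re}\langle F^2u,(K'-E)u\rangle-\tfrac12\sum_{y,y'}(F_y-F_{y'})^2\,\mathrm{Re}\langle\chi_yu,K'\chi_{y'}u\rangle.$$

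By (3.1), the last sum is bounded by $\sum_y\epsilon_ye^{2\varphi(y)}u_y^2$. Here $\epsilon_y\le Cb\,e^{-2\beta}$ for every $y$, and $\epsilon_y\le Cb\,e^{-\kappa b^2/2}$ if $\mathrm{dist}(y,W)\le b$. In both cases $\epsilon_y=o(1)e^{-h(y)}$. Also $E\le e^{-b}e^{-h(y)}$ and $e^{2\varphi}\le2F^2+2$. Applying (3.5) to $Fu$, we obtain

$$c\sum_ye^{-h(y)}F_y^2u_y^2\le\|u\|^2+e^{2L^{3/4}}\|u\|\,\|\chi_{x,L}(K'-E)u\|.$$

Keeping only $y\in B_2(x)$ and using $h\le b$ gives (3.2). ∎

Next we carry this estimate to all scales. The induction follows the scheme of multiscale analysis [14]. We apply it directly to eigenfunctions, in the spirit of [15], so that only the infinite volume bound (2.6) is needed.

A *generalized eigenfunction* is a nonzero polynomially bounded solution of $Ku=Eu$, with $\Pi u=u$ if $\rho>1$. Put

$$\Psi(y)=(1+n_y)\sup_{\text{cell }y}|u|,\qquad\text{so that}\qquad\|\chi_yu\|\le\Psi(y)\le C(1+n_y)\|\chi_{y,2}u\|. \tag{3.6}$$

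Call $x$ an *$m$-peak* if $\Psi(y)\le e^{m|y-x|}\Psi(x)$ for all $y$. Almost surely $\Psi$ is polynomially bounded. So $\Psi(w)e^{-m|y-w|}$ has a maximum in $w$, and any maximizer is an $m$-peak. Hence, for every $y$,

$$\Psi(y)\le e^{-m|y-w|}\Psi(w)\quad\text{for some }m\text{-peak }w. \tag{3.7}$$

**Theorem 3.** Let $\rho\neq1$. There are $E_0,m>0$, scales $L_{i+1}=L_i^{3/2}$, and random sets $S_i(x)\subset J=[0,E_0]$ with two properties.

1. If $x$ is an $m$-peak of a generalized eigenfunction with energy $E\in J$, then $E\in S_i(x)$ for all $i$.
2. If $|x-y|\ge5L_i$, then $\mathbb P(S_i(x)\cap S_i(y)\ne\emptyset)\le\exp[-(\ln L_i)^{3/2}]$.

**Proof**

Take $L_0$ large and $E_0=\exp(-2\lceil(\ln L_0)^2\rceil)$. Put

$$\theta_i=L_i^{1/10},\qquad m_0=L_0^{-1/2},\qquad m_{i+1}=m_i(1-20/\theta_i).$$

Then $m_i\ge m:=m_0/2$. We construct $S_i(x)$ from the impurities in $B_{2L_i}(x)$, so that it contains the energy of every generalized eigenfunction with an $m_i$-peak at $x$. This implies property 1.

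If $x$ is a $1$-peak and $B_{2L}(x)$ is sparse, the Gaussian decay (2.1) and the eigenvalue equation give

$$\|\chi_{x,L}(K'-E)u'\|\le e^{-cL^2}\Psi(x),\qquad u'=\chi_{x,2L}u. \tag{3.8}$$

Indeed, every omitted term comes from a cell $y'$ outside $B_{2L}(x)$ and is controlled by $\Psi(y')\le e^{|y'-x|}\Psi(x)$.

*Initial scale.* Let $S_0(x)=\emptyset$ on $\Omega_{L_0}(x)$, and $S_0(x)=J$ otherwise. An $m_0$-peak at $x$ has $\Psi(x)>0$ and $\|u'\|\le CL_0e^{2\sqrt{L_0}}\Psi(x)$. On $\Omega_{L_0}(x)$, (3.2), (3.6) and (3.8) would then give $\Psi(x)<\Psi(x)$. So both properties hold for $i=0$.

*Induction.* Write $\ell=L_i$, $L=L_{i+1}$, $\theta=\theta_i$ and $\eta=e^{-L^{1/3}}$. If $B_{2L}(x)$ is sparse, let $R(x)$ be the set of $E\in J$ for which some unit vector $v$ supported in $B_L(x)$ has $\|(K'-E)v\|\le\eta$. Otherwise let $R(x)=\emptyset$.

Put $S_{i+1}(x)=J$ if the ball is not sparse, or if $B_L(x)$ contains four sites, mutually at least $5\ell$ apart, whose sets $S_i$ have a common point. Put $S_{i+1}(x)=R(x)$ in the remaining case.

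Suppose that we are in the remaining case and that $x$ is an $m_{i+1}$-peak at energy $E$. It is also an $m_i$-peak. Consider the three annuli $r<|w-x|\le\theta r$ with $r=5\ell,\ 10\theta\ell,\ 20\theta^2\ell$. One of them contains no $m_i$-peak, since otherwise there would be four sites as above. Fix this $r$.

Let $6r\le|y-x|\le10r$. By (3.7), there is an $m_i$-peak $w$ with

$$\Psi(y)\le\exp(-m_i|y-w|+m_{i+1}|w-x|)\,\Psi(x).$$

If $|w-x|\le r$, the exponent is at most $-4m_ir$. If $|w-x|>\theta r$, it is at most $10m_ir-(m_i-m_{i+1})\theta r=-10m_ir$. So $\Psi(y)\le e^{-4m_ir}\Psi(x)$ on this ring.

For $v=\chi_{x,8r}u$ we have

$$(K'-E)v=\chi_{x,8r}(K'-E)u'+[K',\chi_{x,8r}]u'.$$

Each block of the commutator either acts on the ring or joins cells more than $2r$ apart. By (3.1) and (3.8),

$$\|(K'-E)v\|\le CbL^2(e^{-4m_ir}+e^{-cr^2})\Psi(x).$$

Since $m_ir\ge L^{1/3}$ and $\Psi(x)\le Cb\|v\|$, this is at most $\eta\|v\|$. Thus $E\in R(x)$, as required.

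It remains to estimate the probability. Divide $J$ into intervals $I$ of length at most $\eta$, and let $\tilde I$ be the concentric interval of length $12\eta$. Suppose that $R(x)$ meets $I$, with vector $v$. The impurities outside $B_{2L}(x)$ are independent of this event, and the conditional mean of $\|(K-K')v\|$ is at most $e^{-cL^2}$. So $\|(K-K')v\|\le\eta$ with conditional probability at least $\frac12$. Then (2.7) gives $\mathbb P(R(x)\cap I\ne\emptyset)\le CL^2\nu(\tilde I)$. For $|x-y|\ge5L$, independence and (2.6) give

$$\mathbb P(R(x)\cap R(y)\neq\emptyset)\le CL^4\sum_I\nu(\tilde I)^2\le CL^4\eta^\alpha.$$

Let $p_i$ be the supremum of the probabilities in property 2. Four separated sites form two independent pairs, so

$$p_{i+1}\le2e^{-b}+CL^8p_i^2+CL^4\eta^\alpha.$$

Because $2>(3/2)^{3/2}$, the bound on $p_i$ propagates when $L_0$ is large. ∎

The zero modes are controlled through $U$.

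**Theorem 4.** If $\rho\ne1$, then $U$ and $P_0=\Pi-U^*U$ are short ranged.

**Proof**

Put $(V,T)=(U,A)$ for $\rho<1$ and $(V,T)=(U^*,A^*)$ for $\rho>1$, so that $V=K^{-1/2}T$. Define

$$V_\delta=\frac2\pi\int_\delta^{1/\delta}(K+\lambda^2)^{-1}T\,d\lambda=w(K)V.$$

Here $0\le w\le1$ and $1-w(E)\le\min(1,\delta/\sqrt E)+\delta\sqrt E$. By (2.6) and $\tau(H)<\infty$, we have $\mathbb E\|(V-V_\delta)\chi_0\|_2^2\le C\delta^\alpha$.

Take $L=|x|/4$ and $\delta=e^{-\sqrt L}$. By Theorem 2 and Markov's inequality, outside an event of rapidly decreasing probability $\Omega_L(x)$ occurs and

$$\|T\chi_0\|\le L,\qquad\|\chi_{x,L}T\chi_0\|+\|\chi_{x,L}(K-K'\chi_{x,2L})\|\le e^{-cL^2}.$$

For a unit vector $f$ put $u=(K+\lambda^2)^{-1}T\chi_0f$, so that $\|u\|\le L\delta^{-2}$. Apply (3.2) to $\chi_{x,2L}u$ with $E=-\lambda^2$. This gives $\|\chi_xu\|\le\delta^{-3}e^{-L^{3/4}/3}$, and hence $\|\chi_xV_\delta\chi_0\|\le\delta$ for large $L$.

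This block has rank at most $n_0+n_x$. Its Hilbert–Schmidt norm is always at most $1$, because $\mathrm{tr}\,\chi_x\Pi=1$. Therefore $U$ is short ranged. Its blocks are bounded by $1$, so all their moments decrease rapidly, and $U^*U$ is short ranged too. ∎

Theorems 3 and 4 together give the localization theorem.

**Theorem 5.** Let $\rho\ne1$. Almost surely the spectrum of $H$ in $[0,E_0]$ is pure point, and every eigenfunction with $0<E\le E_0$ satisfies $|\psi(z)|\le C_\psi e^{-m|z|}$. Moreover,

$$\mathbb E\sup_f\|\chi_xf(H)\chi_0\|_2\quad\text{is rapidly decreasing}, \tag{3.9}$$

where $f$ runs over Borel functions with $|f|\le1$ that vanish outside $[0,E_0]$.

**Proof**

The operator $(1+|z|)^{-2}1_J(K)$ is almost surely Hilbert–Schmidt. Hence spectrally almost every $E\in J$ has a generalized eigenfunction [16]. It has an $m$-peak $x_0$, by (3.7).

By Theorem 3 and the Borel–Cantelli lemma, almost surely, for every $x_0$ and all large $i$, $S_i(x_0)$ is disjoint from all $S_i(w)$ with $5L_i\le|w-x_0|\le5L_{i+1}$. The $m$-peaks therefore form a bounded set, and (3.7) gives $\Psi(y)\le Ce^{-m|y|}$. This proves the first two assertions. For $\rho<1$ we use $\psi=A^*u$.

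For (3.9) we use an eigenfunction correlator, as in [17]. Let $Q_E$ be the eigenprojections of $K$, and put

$$D(x,y)=\sum_{E\in J}\|\chi_xQ_E\|_2\,\|\chi_yQ_E\|_2\le\sqrt{(1+n_x)(1+n_y)}.$$

Let $7L_i\le|x|<7L_{i+1}$. Except with probability $CL_i^4p_i$, no energy belongs to $S_i$ both at a site of $B_{L_i}(0)$ and at a site of $B_{L_i}(x)$. Then, for each $E$, one of $y=0,x$ has no $m$-peak at that energy within distance $L_i$. By (3.6), (3.7) and Minkowski's inequality,

$$\|\chi_yQ_E\|_2\le C\sum_{|w-y|>L_i}e^{-m|w-y|}(1+n_w)\,\|\chi_{w,2}Q_E\|_2.$$

Summing over $E$ with the Schwarz inequality gives $\mathbb ED(x,0)\le Ce^{-mL_i/2}+CL_i^2p_i^{1/2}$, which is rapidly decreasing. This proves (3.9) for $\rho>1$.

For $\rho<1$ we split $f(H)$ into three parts. The part at $E=0$ is covered by Theorem 4. The part in $(0,\delta]$ contributes at most $C\delta^\alpha$, by (2.6). The rest equals $A^*\tilde f(G)A$ with $|\tilde f|\le1/\delta$, and contributes at most

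$$C\delta^{-1}\sum_{y,y'}e^{-\kappa|x-y|^2-\kappa|y'|^2}\,\mathbb E\big[\sqrt{n_yn_{y'}}\,D(y,y')\big].$$

The sum is rapidly decreasing. Taking $\delta=|x|^{-p}$ with arbitrary $p$ proves (3.9). ∎

In the dilute case considered in [3], the upper limit $E_0$ can also be removed.

**Theorem 6.** Suppose that $g$ has a bounded probability density. There is $\rho_0>0$ such that Theorem 5 holds with $E_0=\infty$ for all $\rho\le\rho_0$.

**Proof**

Mecke's formula and the rank one bound $\int\langle0|1_I(H+g|0\rangle\langle0|)|0\rangle\,dg\le|I|$ of [18] give

$$\int_IE\,d\nu(E)=\tau(A1_I(H)A^*)\le C\rho|I|.$$

Use this if $\inf I\ge|I|^{1/2}$, and Theorem 1 otherwise. We obtain $\nu(I)\le C|I|^{\alpha/2}$ for all short intervals, uniformly for $\rho\le1/(2g_+)$. Since $\nu$ has total mass $\rho$, the induction in Theorem 3 applies to $J=[0,\infty)$, with $L_0$ independent of $\rho$.

An empty cell has $\Psi=0$ and cannot be a peak. We may therefore start with $S_0(x)=\emptyset$ if $n_x=0$, and $S_0(x)=J$ otherwise. Then $p_0\le\rho$, which is small enough for $\rho\le\rho_0$. The proof of Theorem 5 is unchanged. ∎

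## 4. Hall conductance: a relation between the Chern number and the range of zero modes

For a covariant projection $P\le\Pi$, put $v=P|0\rangle$ and $M_p(P)=\mathbb E\int|z|^p|v(z)|^2d^2z$. In units of $e^2/h$ the Hall conductance is

$$\sigma(P)=2\pi i\,\tau\big(P[[P,X_1],[P,X_2]]\big)=2\pi i\,\tau\big([PX_1P,PX_2P]\big).$$

It is additive on orthogonal projections, since the cross terms cancel by cyclicity of $\tau$. In complex coordinates,

$$\sigma(P)=\pi(a_+-a_-),\qquad M_2(P)=a_++a_-, \tag{4.1}$$

where $a_+=\mathbb E\|(1-P)\bar zv\|^2$ and $a_-=\mathbb E\|(1-P)zv\|^2$. The identity $\|(1-\Pi)\bar z\psi\|^2=\|\psi\|^2/\pi$ on $\mathcal H$ gives

$$a_+\ge\tau(P)/\pi,\qquad\sigma(\Pi)=1. \tag{4.2}$$

We use the index theorem of [19] in its continuum form [11]. It states that an ergodic covariant projection has integer $\sigma(P)$ if

$$\sum_x|x|\,\big(\mathbb E\|\chi_xP\chi_0\|_2^3\big)^{1/3}<\infty.$$

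Here $\|\chi_xP\chi_0\|_2\le1$, so by Hölder's inequality $M_8(P)<\infty$ is sufficient.

**Theorem 7.** For $0\le E\le E_0$, we have $\sigma(P_E)=1$ if $\rho<1$ and $\sigma(P_E)=0$ if $\rho>1$. For $\rho<1$ the mean square range of the zero modes is

$$\frac{M_2(P_0)}{M_0(P_0)}=\frac1{\pi(1-\rho)}. \tag{4.3}$$

**Proof**

By (3.9), $M_8(P_E)$ is bounded on $[0,E_0]$, so $\sigma(P_E)$ is an integer. For $P=P_{E'}-P_E$ we have

$$|\sigma(P)|\le\pi M_2(P)\le\pi\,\tau(P)^{3/4}M_8(P)^{1/4}. \tag{4.4}$$

Since $N$ is continuous on $[0,E_0]$, $\sigma(P_E)$ is continuous and hence equal to $\sigma(P_0)$. For $\rho>1$ we have $P_0=0$.

For $\rho<1$ we have $UU^*=1$. Thus $UX_kU^*=X_k+b_k$, where $b_k=[U,X_k]U^*$ is covariant and short ranged by Theorem 4. It follows that

$$\sigma(U^*U)=2\pi i\,\tau\big([X_1,b_2]-[X_2,b_1]+[b_1,b_2]\big)=0.$$

The first two commutators have zero diagonal on $\ell^2$, and the third has zero trace. Therefore $\sigma(P_0)=\sigma(\Pi)=1$.

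For $v=P_0|0\rangle$, the function $zv$ lies in $\mathcal H$ and vanishes at every impurity. So $a_-=0$, and (4.1) gives $M_2(P_0)=1/\pi$. Finally $M_0(P_0)=N(0)=1-\rho$. ∎

The value $\sigma(P_0)=1$ agrees with the finite volume result of [9]. Equation (4.3) gives an exact meaning to the effective magnetic length introduced heuristically there. The relation $a_-=0$ is the trace condition of ideal Chern bands [20], here for a random band.

## 5. Critical system: one impurity per flux quantum

At $\rho=1$ the identity $N(0)=0$ shows that $U$ is unitary. The orthogonalized impurity states then form an orthonormal basis of the level, a random counterpart of the von Neumann lattice. The operator $U$ cannot be short ranged, since the preceding proof would give $\sigma(\Pi)=0$. This is Thouless's obstruction [21]. It does not by itself exclude localized eigenfunctions of $H$. We now show that (3.9) fails.

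**Theorem 8.** If $\rho=1$, then for all sufficiently small $E>0$,

$$M_8(P_E)\ge\big(\ln(1/E)\big)^{1/4}, \tag{5.1}$$

where the value $+\infty$ is allowed. In particular, (3.9) is false for every $E_0>0$.

**Proof**

Put $P=P_E$ and $\Gamma=\ln(1/E)$, and suppose that $M_8(P)<\Gamma^{1/4}$. We show that $0<\sigma(P)<1$, which contradicts the index theorem. The upper bound follows from (4.4) and $N(E)\sim1/\Gamma$. For the lower bound we compare with a slightly stronger field.

Let $s=\Gamma^{-4}$, $t=1+s$ and $R=\Gamma^{2/9}$. Let $H'$ be the operator on $\mathcal H_t$ with form $\sum_jg_j|\psi(z_j)|^2$, for the same impurities. Put $P'=1_{[0,\Gamma^8E]}(H')$. After a dilation, $H'/t$ is our model at density $1/t$. Part 3 of Theorem 1 therefore gives

$$\tau(P')-\tau(P)=O(\Gamma^{-2}\ln\Gamma). \tag{5.2}$$

Write $k=e^{-\pi s|z|^2/2}$. If $\psi\in\mathrm{ran}\,P$ and $\|\psi\|\le1$, then $k\psi$ and $zk\psi$ belong to $\mathcal H_t$. Their $H'$-forms are at most $E$ and $E/s$, because $k\le1$ and $|z|^2k^2\le1/s$. Hence

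$$\|(1-P')k\psi\|\le\Gamma^{-4},\qquad\|(1-P')zk\psi\|\le\Gamma^{-2}. \tag{5.3}$$

For $|w|\le R$, let $v_w=P(\cdot,w)$ and $v'_w=P'(\cdot,w)$ be the columns of the two kernels. Then

$$\|v_w'-v_w\|^2=P'(w,w)-P(w,w)+2\,\mathrm{Re}\big[v_w(w)-(P'v_w)(w)\big].$$

The bracket equals

$$(1-k(w))v_w(w)+\big((1-P')kv_w\big)(w)-\langle v'_w,(1-k)v_w\rangle.$$

The middle term is $O(\Gamma^{-4})$, by (5.3) and the pointwise bound in $\mathcal H_t$. Since $1-k\le Cs|z|^2$, the other two have mean $O\big(s(R^2+M_4(P)^{1/2})\big)=O(\Gamma^{-3})$. Using (5.2) and integrating over $w$, we obtain

$$\mathbb E\|(P'-P)1_{|z|\le R}\|_2^2\le CR^2\,\Gamma^{-2}\ln\Gamma.$$

For $v=v_0$ we have

$$\|(1-P)zv\|\le\|(1-P')zkv\|+\|(1-k)zv\|+R\,\|(P'-P)1_{|z|\le R}\|_2+\|1_{|z|>R}\,zv\|.$$

Taking the mean square gives

$$a_-\le C\big(\Gamma^{-4}+s^2M_6(P)+R^4\Gamma^{-2}\ln\Gamma+R^{-6}M_8(P)\big)=O(\Gamma^{-13/12}).$$

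By (4.1) and (4.2), $\sigma(P)\ge N(E)-O(\Gamma^{-13/12})>0$. This proves (5.1). Finally, (3.9) would bound $M_8(P_E)$ uniformly for $E\le E_0$, which contradicts (5.1). ∎

## 6. Summary and outlook

We have determined the behavior near the lowest Landau level for repulsive Poisson point impurities of every density, including identical ones.

| Density | Weight of the zero modes | Dynamical localization on some $[0,E_0]$ | Hall conductance there |
|---|---|---|---|
| $\rho<1$ | $1-\rho$ | holds | $e^2/h$ |
| $\rho=1$ | $0$ | fails | not determined |
| $\rho>1$ | $0$ | holds | $0$ |

Neither a minimum distance between impurities nor an excluded window around the level is needed. The root mean square range of the zero modes diverges exactly as $(1-\rho)^{-1/2}$ as $\rho\uparrow1$. For dilute impurities with a bounded density of strengths, localization holds in the whole band.

All results concern the Hamiltonian projected on the lowest level. Landau level mixing would require a substitute for Theorem 1. We have not determined the size of $E_0$ near $\rho=1$, the spectrum above $E_0$ outside the dilute case, or the spectral type at $\rho=1$. The exponent in (5.1) is not claimed to be optimal.
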